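\documentclass[12pt]{article}

\usepackage{amsmath, amsfonts, amssymb, amsthm, enumerate}
\usepackage[left=3cm, right=2.5cm, top=2.5cm, bottom=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large \bf Speed of extinction for populations of continuous state branching processes in L\'evy environments:\\[3mm] exact asymptotics at the survival threshold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.3cm}

\begin{abstract}
\noindent
We consider cells that divide and die, and whose parasite loads evolve as continuous state branching processes in L\'evy environments. We determine how long the infection lasts at the critical death rate. The probability that it is still present at time $t$ is equivalent to $C\exp\{-ct^{1/3}\}$ if the load along a typical line is weakly subcritical, and to $Ct^{1/3}\exp\{-ct^{1/3}\}$ if it is intermediate subcritical, with $c$ explicit in both cases. We also obtain the exact behaviour of the probability of persistence as the death rate increases to its critical value, the limit law of the extinction time for a large initial load, and the $Q$-process. The same argument solves Kesten's survival problem for non-arithmetic branching random walks with absorption, and shows that their consistent maximal displacement converges in law after centring. Results of this precision were available for branching Brownian motion. The proof constructs matching sub- and supersolutions of the nonlinear equation for the survival probability.
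\end{abstract}

\section{Introduction and main results}

Continuous state branching processes in L\'evy environments (CBLEs) describe populations exposed to two sources of randomness. Individuals reproduce independently, while a L\'evy process acts on all of them at once. These processes were constructed by He et al. \cite{HLX} and by Palau and Pardo \cite{PP}. Their speed of extinction was computed for stable branching mechanisms by Bansaye et al. \cite{BPS13}, Li and Xu \cite{LX} and Palau et al. \cite{PPS}. More general mechanisms were treated by Bansaye et al. \cite{BPS21} in the critical regime, and by Cardona-Tob\'on and Pardo in the strongly and intermediate subcritical regimes \cite{CP1} and in the weakly subcritical regime \cite{CP2}.

A main application of these rates is to cell division with parasite infection. In the model of Bansaye and Tran \cite{BT}, a continuous counterpart of Kimmel's model \cite{B08}, parasites multiply inside each cell and are shared at random when the cell divides. The load along a typical line of descent is a CBLE, so its survival probability gives the mean number of infected cells; see \cite{BPS13}, and Marguet and Smadi \cite{MS1,MS2} for models where cells may die. This mean singles out a critical death rate. In discrete time, Alsmeyer and Gr\"ottrup \cite{AG} proved that the corresponding criterion does decide whether the infection can persist.

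The rates for a single line do not tell us how fast the whole infection disappears at this threshold. In the weakly and intermediate subcritical regimes the mean number of infected cells then decays like a power of $t$, but it is carried by extremely rare events. To our knowledge, the survival probability has not been determined in these cases.

The difficulty is that of a classical problem. Kesten \cite{K} proved that branching Brownian motion with absorption and critical drift survives until time $t$ with probability $\exp\{-ct^{1/3}+O(\log^2 t)\}$. Berestycki et al. \cite{BBS14} found this probability up to a bounded factor (see also Roberts \cite{Ro}), and Maillard and Schweinsberg \cite{MSch} obtained an exact equivalent. The probability of eternal survival for a nearly critical drift was found in \cite{BBS11}. All these works use explicit formulas for Brownian motion in a strip. For branching random walks, the results we know of concern the logarithm of the survival probability: see A\"id\'ekon and Jaffuel \cite{AJ} at criticality, and Gantert et al. \cite{GHS} and B\'erard and Gou\'er\'e \cite{BG} near it. The related consistent maximal displacement is known to first order, by Fang and Zeitouni \cite{FZ} and Faraud et al. \cite{FHS}.

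In this article we obtain exact equivalents, both for the infection and for branching random walks with absorption. We allow general jumps in the environment, and any branching mechanism that satisfies Grey's condition and has a moment of order larger than one. The results all follow from one theorem on branching Markov chains which resemble a branching random walk far to the right of the origin.

In the weakly subcritical regime, small loads act as an absorbing boundary for the logarithm of the load. The survival probability, as a function of the initial load, is a front which moves away from this boundary like $t^{1/3}$. We locate the front up to an error $o(1)$ by joining three approximations: a harmonic function near the boundary, a sine profile with one correction term in the middle, and a travelling wave at the front.

In the intermediate regime the total load is a martingale, and the boundary becomes reflecting. This changes the constant in the exponent and produces a factor $t^{1/3}$. The harmonic function is replaced by the solution of a Poisson equation.

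\subsection{Preliminaries}\label{sec:prelim}

Let $\varrho\ge0$, let $\mu$ be a measure on $(0,\infty)$ with $\int(x\wedge x^2)\mu(\dd x)<\infty$, and put
\[
\psi_0(\lambda)=\varrho^2\lambda^2+\int_{(0,\infty)}\big(e^{-\lambda x}-1+\lambda x\big)\mu(\dd x),\qquad\lambda\ge0 .
\]
Let $\xi$ be a L\'evy process started from $0$. The CBLE with parameters $(\psi_0,\xi)$ is the non-negative Markov process $Z$ constructed in \cite{HLX,PP}, the linear part of the branching mechanism being included in the drift of $\xi$. It satisfies
\begin{equation}\label{eq:laplace}
\E_z\big[e^{-\lambda Z_t}\,\big|\,\xi\big]=\exp\big\{-zv_t(0,\lambda e^{\xi_t},\xi)\big\},\qquad \E_z[Z_t\,|\,\xi]=ze^{\xi_t},
\end{equation}
where $v_t$ solves the backward equation
\begin{equation}\label{eq:backward}
\frac{\partial}{\partial s}v_t(s,\lambda,\xi)=e^{\xi_s}\psi_0\big(v_t(s,\lambda,\xi)e^{-\xi_s}\big),\qquad v_t(t,\lambda,\xi)=\lambda .
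\end{equation}

We now describe the cell population. Under $\PP_z$ it starts from one cell with load $z>0$. Each cell divides at rate $r>0$, and dies with its parasites at rate $d\ge0$. During its life, its load evolves as a CBLE driven by its own copy of $\xi$. At division the two daughters receive fractions $\Theta$ and $1-\Theta$ of the load, where $\Theta$ is a random variable in $(0,1)$. All these ingredients are independent, within a cell and between cells. A cell is infected if its load is positive. We write $(\mathcal F_t)$ for the natural filtration and $T_0$ for the first time at which no living cell is infected. The model of \cite{BT} with constant division rate corresponds to $\mu=0$, $\xi_t=gt$ and $d=0$.

For a cell $i$ alive at time $t$, let $\xi^i$ be the path obtained by concatenating the environments of its ancestors and adding, at each division, the logarithm of the fraction received. Given the genealogy, the fractions and the environments, the load of $i$ satisfies \eqref{eq:laplace} with $\xi^i$ in place of $\xi$. The many-to-one formula (see \cite{BDMT}) reads
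\begin{equation}\label{eq:mto}
\E\Big[\sum_{i\text{ alive at }t}F(\xi^i_s,s\le t)\Big]=e^{(r-d)t}\,\E\big[F(\xi^*_s,s\le t)\big].
\end{equation}
Here $\xi^*$ is the sum of $\xi$ and an independent compound Poisson process of rate $2r$, whose jumps are distributed as $\log\Theta$ or $\log(1-\Theta)$ with equal probabilities. In particular $\E[\sum_ie^{\theta\xi^i_t}]=e^{(\Lambda(\theta)-d)t}$, where
\[
\Lambda(\theta)=\log\E\big[e^{\theta\xi_1}\big]+r\Big(\E\big[\Theta^\theta+(1-\Theta)^\theta\big]-1\Big).
\]

\begin{assumption}\label{a:branching}
For some $\beta\in(0,1]$,
\[
\int_1^\infty\frac{\dd\lambda}{\psi_0(\lambda)}<\infty\qquad\text{and}\qquad\int_1^\infty x^{1+\beta}\mu(\dd x)<\infty .
\]
\end{assumption}

\begin{assumption}\label{a:env}
The process $\xi$ is not compound Poisson. There exist $\gamma\in(0,1]$ and $\vartheta>\gamma$ such that $\E[e^{\vartheta\xi_1}]<\infty$, $\Lambda'(\gamma)=0$ and $d_c:=\Lambda(\gamma)\ge0$.
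\end{assumption}

The CBLE with parameters $(\psi_0,\xi^*)$ is weakly subcritical if $\gamma<1$ and intermediate subcritical if $\gamma=1$. Under the hypotheses of \cite{CP2} and \cite{CP1}, the mean number of infected cells is then of order $t^{-3/2}e^{(d_c-d)t}$ and $t^{-1/2}e^{(d_c-d)t}$, respectively.

We also need branching random walks. Each particle has a finite random number $K$ of children, with displacements $V_1,\dots,V_K$, independently of the other particles. The walk starts from $0$, and $V(v)$ denotes the position of the particle $v$. Define the law of a random variable $Y$ by $\E[f(Y)]=\E[\sum_ie^{V_i}f(V_i)]$.

\begin{assumption}\label{a:brw}
We have $\E[\sum_ie^{V_i}]=1$ and $\E[Y]=0$, and the law of $Y$ is not supported by $s\mathbb Z$ for any $s>0$. Moreover, for some $\eps\in(0,1)$,
\[
\E\Big[K^\eps\sum_ie^{\theta V_i}\Big]<\infty\qquad\text{whenever }|\theta-1|\le\eps .
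\]
\end{assumption}

We put $\sigma^2=\E[Y^2]$ and $m_3=\E[Y^3]$. Under Assumption \ref{a:brw}, the derivative martingale $-\sum_{|v|=n}V(v)e^{V(v)}$ converges a.s. Its limit is non-negative and not identically zero, and a suitable multiple $D$ of it satisfies
\begin{equation}\label{eq:D}
D\stackrel{(d)}{=}\sum_ie^{V_i}D_i,\qquad 1-\E\big[e^{-\lambda D}\big]\sim\lambda\log(1/\lambda)\quad\text{as }\lambda\downarrow0,
\end{equation}
where the $D_i$ are independent copies of $D$, independent of $(V_i)$. See Biggins and Kyprianou \cite{BK1,BK2} and, under weaker moment conditions than ours, Buraczewski et al. \cite{BIM}. We write $\mathbf e$ for a standard exponential variable independent of $D$.

When $d=d_c$, the points $\gamma\xi^i_{n\tau}$ form such a branching random walk for a suitable $\tau>0$ (see Lemma \ref{l:cell}). For the cell population, $D$ refers to this walk.

\subsection{Main results}

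In the first four theorems, Assumptions \ref{a:branching} and \ref{a:env} are in force. We start with the speed of extinction at the threshold.

\begin{theorem}[Weakly subcritical regime]\label{t:weak}
Suppose that $\gamma<1$ and $d=d_c$, and put
\[
R(t)=\Big(\frac{3\pi^2\gamma^2\Lambda''(\gamma)}{2}\,t\Big)^{1/3}.
\]
There exist $b\in\R$ and a positive concave function $U$, with $U(z)\sim\gamma z^\gamma\log z$ as $z\to\infty$, such that for every $z>0$,
\[
\lim_{t\to\infty}e^{R(t)}\,\PP_z(T_0>t)=e^{-b}\,U(z).
\]
\end{theorem}

\begin{theorem}[Intermediate subcritical regime]\label{t:inter}
Suppose that $\gamma=1$ and $d=d_c$, and put
\[
R(t)=\Big(\frac{3\pi^2\Lambda''(1)}{8}\,t\Big)^{1/3}.
\]
There exists $b\in\R$ such that for every $z>0$,
\[
\lim_{t\to\infty}\frac{e^{R(t)}}{R(t)}\,\PP_z(T_0>t)=\frac2\pi\,e^{-b}z .
\]
\end{theorem}

The constant $b$ is given in \eqref{eq:b} below. It also governs the extinction time of a heavy infection, and the way in which the probability of persistence vanishes at $d_c$.

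\begin{theorem}\label{t:more}
Let $R$, $U$ and $b$ be as above.
\begin{enumerate}[(i)]
\item If $d=d_c$, then as $z\to\infty$ the law of $R(T_0)-\gamma\log z$ under $\PP_z$ converges weakly on $[-\infty,\infty)$ to the law of $\log(D/\mathbf e)-b$.
\item If $d_c>0$, then for every $z>0$, as $d\uparrow d_c$,
\[
\PP_z(T_0=\infty)\sim
\begin{cases}
e^{3/4-b}\,U(z)\,e^{-R_d},& R_d=\pi\gamma\sqrt{\dfrac{\Lambda''(\gamma)}{2(d_c-d)}},\quad\text{if }\gamma<1,\\[4mm]
\dfrac2\pi\,e^{3/4-b}\,z\,R_d\,e^{-R_d},& R_d=\dfrac\pi2\sqrt{\dfrac{\Lambda''(1)}{2(d_c-d)}},\quad\ \text{if }\gamma=1 .
\end{cases}
\]
\end{enumerate}
\end{theorem}

Next we condition the infection to survive. When $\gamma=1$ we set $U(z)=z$, and in both regimes $U(0)=0$.

\begin{theorem}[$Q$-process]\label{t:Q}
Suppose that $d=d_c$, and let $\mathcal M_s$ be the sum of the values of $U$ at the loads of the cells alive at time $s$. Then $\mathcal M$ is a martingale and, for $z>0$, $s\ge0$ and $A\in\mathcal F_s$,
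\[
\lim_{t\to\infty}\PP_z(A\,|\,T_0>t)=\E_z\Big[\frac{\mathcal M_s}{U(z)}\mathbf 1_A\Big].
\]
\end{theorem}

Our last result concerns branching random walks. The consistent maximal displacement is
\[
\mathcal L_n=\min_{|v|=n}\ \max_{0\le k\le n}\big(-V(v_k)\big),
\]
where $v_k$ is the ancestor of $v$ in generation $k$ and $\min\emptyset=\infty$. Thus $\{\mathcal L_n\le x\}$ is the event that the walk started from $x$, with absorption in $(-\infty,0)$, survives until generation $n$. For $x\ge0$, let $H(x)$ be $x$ plus the mean undershoot below $0$ of the random walk started from $x$ with steps distributed as $Y$.

\begin{theorem}[Branching random walk with absorption]\label{t:brw}
Suppose that Assumption \ref{a:brw} holds and put $R_n=(3\pi^2\sigma^2n/2)^{1/3}$. There exists $b\in\R$ such that for every $x\ge0$,
\[
\lim_{n\to\infty}e^{R_n}\,\PP(\mathcal L_n\le x)=e^{-b}H(x)e^{x}.
\]
Moreover, $\mathcal L_n-R_n$ converges in law on $(-\infty,\infty]$ to $b-\log(D/\mathbf e)$.
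\end{theorem}

\subsection{Comments about our results}

Two ingredients of our approach are not new. The picture of a travelling wave continued by a sine profile is due to Brunet and Derrida \cite{BD}, and Derrida and Simon \cite{DS} used it to predict the behaviour of absorbed branching random walks. Sub- and supersolutions built on this picture were used by B\'erard and Gou\'er\'e \cite{BG} to find the near-critical survival probability up to polynomial factors. We also note that the two constants $3\pi^2/2$ and $3\pi^2/8$ occur, on the logarithmic scale, in the work of Faraud et al. \cite{FHS} on biased random walks on trees.

What we add is a construction precise enough to lose no constant factor, for general jumps and for both kinds of boundary. The front moves with speed of order $t^{-2/3}$, so a bounded shift in time does not affect its position in the limit. It is therefore enough to compare the true solution with each barrier at a single time, and no separate proof of convergence to the wave is needed. Mollifying the wave with a kernel of compact Fourier support removes the need for any Diophantine or density condition on the jumps.

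We do not use the asymptotic results of \cite{CP1,CP2}, nor the lower bound $\psi_0(\lambda)\ge C\lambda^{1+\beta}$ assumed in \cite{CP1}. We have not tried to optimise the moment conditions. Arithmetic branching random walks are not covered. Neither is the threshold when the typical line is strongly subcritical, critical or supercritical, where we expect polynomial rates.

\section{Proofs}

\subsection{Preliminaries on branching Markov chains}

Let $\X$ be $\R$ or $[0,\infty)$. A particle at $x\in\X$ is replaced, independently of the others, by $K$ particles at $X_1,\dots,X_K\in\X\cup\{-\infty\}$, and those at $-\infty$ are discarded. We write $x_+=x\vee0$ and $[t]=(t\vee0)\wedge1$. For a real function $u$ on $\X$, with the convention $u(-\infty)=0$, put
\[
Mu(x)=\E_x\Big[\sum_iu(X_i)\Big],\qquad \T u(x)=\E_x\Big[1-\prod_i\big(1-[u(X_i)]\big)\Big].
\]
The probability that generation $n$ is non-empty is $q_n=\T^n1$. We also use the kernels
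\[
Qf(x)=e^{-x}M(e^{\,\cdot}f)(x),\qquad Pf(x)=\E[f(x+Y)],\qquad \check Pf(y)=\E[f(y-Y)].
\]

\begin{assumption}\label{a:close}
For each $x$, the vector $(X_i)$ can be coupled with a vector $(V_i)$ of the same length $K$, whose law does not depend on $x$ and satisfies Assumption \ref{a:brw}, in such a way that
\begin{gather}
q_1(x)\le Ce^x,\qquad
\E_x\Big[K^\eps\sum_ie^{\theta X_i}\Big]\le
\begin{cases}Ce^{\theta x},&x\ge0,\ |\theta-1|\le\eps,\\ Ce^{x},&x<0,\ 1\le\theta\le1+\eps,\end{cases}\label{eq:mom}\\
\E_x\Big[\sum_i\big|e^{X_i}-e^{x+V_i}\big|\Big]\le Ce^{(1-\eps)x},\qquad x\ge0.\label{eq:close}
\end{gather}
\end{assumption}

From now on $\delta_0=\eps/2$ and $\delta=\eps/4$. The next assumption says that the boundary is either absorbing or reflecting.

\begin{assumption}\label{a:bdry}
One of the following holds.
\begin{enumerate}
\item[(A)] There is a bounded function $\chi$ on $\X$, with $\inf\chi>0$ and a limit at $+\infty$, such that $(1-Q)\chi\ge e^{-\delta x_+}$. There is a function $H>0$ such that $QH=H$ and $H-x_+$ is bounded and has a limit $\ell$ at $+\infty$. We then put $\omega=\pi$.
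\item[(B)] We have $Q1=1$. For every measurable $g=O(e^{-\delta x_+})$, the equation $(1-Q)\Gamma=g$ has a solution such that $\Gamma-\lambda x_+$ is bounded for some $\lambda\in\R$. We then put $\omega=\pi/2$.
\end{enumerate}
\end{assumption}

A family of chains indexed by small $\kappa>0$, with operators $M_\kappa$ and $\T_\kappa$, is called a \emph{perturbation} if \eqref{eq:mom} holds for it uniformly in $\kappa$ and
\begin{equation}\label{eq:pert}
M_\kappa=e^\kappa M,\qquad 0\le\T_\kappa u-\T u\le(e^\kappa-1)Mu\quad\text{for all }u:\X\to[0,1].
\end{equation}
Finally, set
\[
a=\frac{\omega^2\sigma^2}{2},\qquad R_n=(3an)^{1/3},\qquad w(y)=1-\E\big[\exp\{-e^{-y}D\}\big],
\]
and let $\Pi(R,x)$ be $H(x)e^{x-R}$ in case (A) and $\frac2\pi Re^{x-R}$ in case (B).

\begin{theorem}\label{t:general}
Under Assumptions \ref{a:close} and \ref{a:bdry}, there exists $b\in\R$ with the following properties.
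\begin{enumerate}[(i)]
\item For every $x\in\X$, $q_n(x)\sim e^{-b}\,\Pi(R_n,x)$ as $n\to\infty$.
\item If $x_n-R_n\to b-y$ with $y\in\R$, then $q_n(x_n)\to w(y)$.
\item For any perturbation and every $x\in\X$, the probability of eternal survival from $x$ is equivalent to $e^{3/4-b}\,\Pi(\sqrt{a/\kappa},x)$ as $\kappa\downarrow0$.
\end{enumerate}
\end{theorem}

We first collect some elementary facts. The operator $\T$ preserves order and $\T u\le\T1$ for every $u$. The function $t\mapsto\prod_i(1-[tu_i])$ is convex on $[0,\infty)$ when $u_i\ge0$, being a product of non-negative, non-increasing convex functions. Hence
\begin{equation}\label{eq:subhom}
\T(tu)\le t\,\T u\qquad\text{for }u\ge0,\ t\ge1 .
\end{equation}
We also have
\begin{equation}\label{eq:lip}
\Big|\prod_i(1-[u_i])-\prod_i(1-[u_i'])\Big|\le\sum_i|u_i-u_i'| .
\end{equation}
The difference between $M$ and $\T$ is described by
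\[
\Psi\big((u_i)\big)=\sum_iu_i-1+\prod_i(1-[u_i]).
\]
This function is non-decreasing on $\R^K$, with slope at least $1-\prod_{j\ne i}(1-[u_j])$ in the variable $u_i$. If all $u_i\ge0$ and $\Sigma=\sum_iu_i$, then
\begin{equation}\label{eq:Psi}
0\le\Psi\le\Sigma\wedge\Sigma^2\le K^\eps\sum_iu_i^{1+\eps}.
\end{equation}

\begin{lemma}\label{l:basic}
\begin{enumerate}[(i)]
\item Let $f$ be locally Lipschitz on $\R$ with $|f|+|f'|\le(1+x_+)^2$ a.e., and let $u=e^{\,\cdot}f$. Then for $x\ge0$,
\[
|Qf(x)-Pf(x)|\le e^{-x}\,\E_x\Big[\sum_i|u(X_i)-u(x+V_i)|\Big]\le Ce^{-\delta_0x}.
\]
\item Let $L\ge0$ and suppose that $u(x)\le e^{x-L}C'(1+(L-x)_+)$ on $\X$. Then, with $C$ depending on $C'$ but not on $L$,
\[
e^{L-x}\,\E_x\big[\Psi\big((u(X_i))\big)\big]\le Ce^{-\delta_0(L-x_+)}\qquad\text{for }x\le L.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\bar X_i=X_i\vee(x+V_i)$. As a function of $e^x$, the function $u$ has derivative $f+f'$. Therefore
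\[
|u(X_i)-u(x+V_i)|\le\big(1+(\bar X_i)_+\big)^2\big|e^{X_i}-e^{x+V_i}\big|.
\]
By \eqref{eq:close}, the terms with $\bar X_i\le4x$ contribute at most $C(1+x)^2e^{(1-\eps)x}$ to the expectation. Each of the other terms is at most $Ce^{(1+\eps)\bar X_i-2\eps x}$, and by \eqref{eq:mom} they contribute at most $Ce^{(1-\eps)x}$.

(ii) Since $\Psi$ is non-decreasing, we may replace $u$ by its upper bound. Then $u(x)^{1+\eps}\le C(e^{(1+\eps/2)(x-L)}+e^{(1+\eps)(x-L)})$, and we conclude by \eqref{eq:Psi} and \eqref{eq:mom}.
\end{proof}

In case (B), Lemma \ref{l:basic}(i) and \eqref{eq:mom} show that $g=(Q-1)x_+^2-\sigma^2$ is $O(e^{-\delta_0x_+})$. Adding to $x_+^2$ the corresponding function $\Gamma$, we get a function $J$ and a number $\ell$ such that
\begin{equation}\label{eq:J}
(Q-1)J=\sigma^2,\qquad J(x)=x_+^2+2\ell x_++O(1).
\end{equation}
Thus $\ell$ is defined in both cases.

\subsection{The travelling wave}

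Near the front we use the variable $y$, the distance below the front, and we replace the chain by the branching random walk. For a function $F=O(1+y_+)$ on $\R$, put
\[
NF(y)=e^y\,\E\Big[\Psi\Big(\big(e^{V_i-y}F(y-V_i)\big)\Big)\Big],\qquad \mathcal DF=(1-\check P)F+NF.
\]
Equivalently,
\begin{equation}\label{eq:Ddef}
\mathcal DF(y)=F(y)-e^y\,\E\Big[1-\prod_i\big(1-[e^{V_i-y}F(y-V_i)]\big)\Big].
\end{equation}
The proof of Lemma \ref{l:basic}(ii) gives $NF(y)\le Ce^{-\delta_0y}$ for $y\ge0$, and $NF\ge0$ if $F\ge0$.

Let $W(y)=e^yw(y)$. By \eqref{eq:D} we have $\mathcal DW=0$ and $W(y)\sim y$ as $y\to+\infty$. The function $w$ is positive and decreasing, and $|w'|\le w$. Hence $W$ and $|W'|$ are $O(e^y\wedge(1+y_+))$. It follows that $NW=(\check P-1)W$ is $O(e^{-\delta_0|y|})$, and we may define
\[
k_0=\frac{m_3}{3\sigma^2}-\frac2{\sigma^2}\int_\R y\,NW(y)\,\dd y .
\]
We shall prove Theorem \ref{t:general} with
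\begin{equation}\label{eq:b}
b=\frac34-\ell-k_0\quad\text{in case (A)},\qquad b=\frac34-\ell-k_0-\frac{m_3}{6\sigma^2}\quad\text{in case (B)}.
\end{equation}

The next lemma replaces $W$ by strict super- and subsolutions with regular tails. In any statement containing $\pm$, all the upper signs or all the lower signs are to be taken together.

\begin{lemma}\label{l:wave}
For every $\eta\in(0,1)$ there exist Lipschitz functions $W^\pm$, numbers $k^\pm$ and constants $c,C>0$ with the following properties.
\begin{enumerate}[(i)]
\item We have $\inf W^+>0$. As $\eta\to0$, $k^\pm\to k_0$ and $W^\pm\to W$ locally uniformly.
\item The function $G(y)=W^\pm(y)-y_+-k^\pm$ satisfies $|G(y)|\le C(1+y_+)^{-1}$ and $|G'(y)|\le C(1+y_+)^{-2}$ a.e.
\item For all large $y$, $\pm(1-\check P)W^\pm(y)\ge c(1+y)^{-3}$.
\item For all $y\in\R$, $\pm\mathcal DW^\pm(y)\ge c(1+y_+)^{-3}$.
\end{enumerate}
\end{lemma}

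\begin{proof}
\textit{Step 1: making the inequalities strict.} Let $\chi_0(y)=C_0-(1+y_+)^{-1}$ with $C_0>1$. We have $(1-\check P)\chi_0\ge-1$ everywhere. By Taylor's formula there is $A_0$, independent of $C_0$, such that $(1-\check P)\chi_0(y)\ge\frac12\sigma^2(1+y)^{-3}$ for $y\ge A_0$. Put
\[
p(y)=\E\Big[\sum_ie^{V_i}\Big(1-\prod_{j>i}\big(1-w(y-V_j)\big)\Big)\Big].
\]
This function is non-increasing. It is positive, because $\E[K]=\E[e^{-Y}]>1$ and so $\PP(K\ge2)>0$. Changing the arguments of $\Psi$ one at a time, in the order $i=1,2,\dots$, and using the lower bound on its slopes, we obtain
\[
\pm\big(N(W\pm\eta\chi_0)-NW\big)\ge\eta(C_0-1)p .
\]
Fix $C_0$ so that $(C_0-1)p(A_0)\ge2$. Since $\mathcal DW=0$, it follows that
\begin{equation}\label{eq:strict}
\pm\mathcal D(W\pm\eta\chi_0)(y)\ge c\eta(1+y_+)^{-3},\qquad y\in\R .
\end{equation}

\textit{Step 2: smoothing.} Let $\rho\ge0$ be an even Schwartz function with integral $1$ whose Fourier transform $\widehat\rho(t)=\int e^{-ity}\rho(y)\dd y$ has compact support. For $h\in(0,1]$, put $\rho_h=h^{-1}\rho(\cdot/h)$ and $W_h=W*\rho_h$. Then
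\begin{equation}\label{eq:moll}
|W_h-W|\le Ch(1+y_+),\qquad (\check P-1)W_h=NW*\rho_h=O\big((1+|y|)^{-4}\big),
\end{equation}
uniformly in $h$. Because $Y$ is non-arithmetic and has all moments, the function
\[
\zeta(t)=\frac{t^2}{1-\E[e^{-itY}]}=\frac2{\sigma^2}\Big(1+\frac{im_3t}{3\sigma^2}+O(t^2)\Big)
\]
is smooth on $\R$. The Fourier transform of $W_h$ is a distribution with compact support. Taking transforms in \eqref{eq:moll} and multiplying by $\zeta$, we find that the transform of $W_h''$ is $\zeta(t)\widehat{NW}(t)\widehat\rho(ht)$. This is a smooth function with compact support, so $W_h''$ is a Schwartz function. Since $W_h(-\infty)=0$,
\[
W_h(y)=\int_{-\infty}^y(y-s)W_h''(s)\dd s=y\int_\R W_h''(s)\dd s-\int_\R sW_h''(s)\dd s+\int_y^\infty(s-y)W_h''(s)\dd s .
\]
The coefficient of $y$ equals $1$, because $W_h(y)\sim y$. The constant term is $-i(\zeta\widehat{NW})'(0)=k_0$, because $\widehat\rho\,'(0)=0$. The last term and its derivative decay faster than any power as $y\to+\infty$.

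\textit{Step 3.} Put $W^\pm=W_h\pm\eta\chi_0$ and $k^\pm=k_0\pm\eta C_0$, with $h\le\eta$. Properties (i) and (ii) follow from Step 2. We have $NW^+\ge0$, and $NW^-(y)\le Ce^{-\delta_0y}$ for $y\ge0$, uniformly in $h$. Together with \eqref{eq:moll}, this gives $A_1$, depending on $\eta$ but not on $h$, such that (iii) and (iv) hold for $y\ge A_1$. For $y\le A_1$, \eqref{eq:Ddef} and \eqref{eq:lip} give
\[
|\mathcal DW^\pm-\mathcal D(W\pm\eta\chi_0)|\le(1+\check P)|W_h-W|\le Ch(1+A_1).
\]
By \eqref{eq:strict}, property (iv) holds there too if $h$ is small enough.
\end{proof}

\subsection{Sub- and supersolutions}

We treat together the evolution in time, labelled $\iota=1$, and the stationary problem for a perturbation, labelled $\iota=0$:
\begin{itemize}
\item if $\iota=1$, we put $R=R_n$, $\kappa=R_{n+1}-R_n$ and $\T_*=\T$;
\item if $\iota=0$, the parameter $\kappa$ is given, and we put $R=\sqrt{a/\kappa}$ and $\T_*=\T_\kappa$.
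\end{itemize}
In both cases $\kappa=aR^{-2}+O(R^{-5})$. We write $R'=R+\iota\kappa$. Fix $\eta\in(0,1)$ and a sign. Constants may now depend on $\eta$, but not on $R$ or $x$. The barrier is the sum of three terms.

\medskip
\textit{The boundary term.} In case (A), put $\alpha_R=1$ and
\[
H^\pm=H\pm\eta\chi,\qquad\ell^\pm=\ell\pm\eta\chi(+\infty),\qquad B=H^\pm-x_+-\ell^\pm .
\]
In case (B), let $\Gamma$ be a solution of $(1-Q)\Gamma=e^{-\delta x_+}$ as in Assumption \ref{a:bdry}, and let $J^\pm=J\mp\eta\Gamma$. Then $J^\pm=x_+^2+2\ell^\pm x_++O(1)$ with $\ell^\pm=\ell+O(\eta)$. Put $\alpha_R=1/R$ and
\[
B=-\frac\pi4\big(J^\pm-x_+^2-2\ell^\pm x_+\big).
\]
In both cases $B$ is bounded, and $\alpha_RB(x)\to0$ as $x$ and $R$ tend to $+\infty$. By Lemma \ref{l:basic}(i),
\begin{equation}\label{eq:B}
\pm(1-Q)B(x)\ge ce^{-\delta x}-Ce^{-\delta_0x},\qquad x\ge0 .
\end{equation}

\textit{The middle term.} Let $\varphi_0(s)=\omega^{-1}\sin(\omega(1-s))$. Let $\varphi_1$ be a smooth function with compact support which solves, on $[0,1]$,
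\begin{equation}\label{eq:ode}
\frac{\sigma^2}2\varphi_1''+a\varphi_1=\iota a\big(\varphi_0-s\varphi_0'\big)-\frac{m_3}6\varphi_0'''\mp\eta .
\end{equation}
Its initial values $(\varphi_1(0),\varphi_1'(0))$ are $(\ell^\pm,0)$ in case (A) and $(0,-\pi\ell^\pm/2)$ in case (B). Put
\[
S_R(x)=R\,\varphi_0(x/R)+\varphi_1(x/R),\qquad b^\pm=\varphi_1(1)-k^\pm,\qquad L=R+b^\pm .
\]
To compute $b^\pm$, multiply \eqref{eq:ode} by $2\varphi_0/\sigma^2$ and integrate by parts over $[0,1]$. Using $\varphi_0(1)=0$, $\varphi_0'(1)=-1$ and $\int_0^1\varphi_0^2=1/(2\omega^2)$, we get
\[
\varphi_1(1)+\ell^\pm=\frac{3\iota}4-\frac{m_3\,\omega^2\varphi_0(0)^2}{6\sigma^2}\mp\frac{2\eta}{\sigma^2}\int_0^1\varphi_0(s)\dd s .
\]
Therefore
\begin{equation}\label{eq:blimit}
\lim_{\eta\to0}b^\pm=b-\frac34(1-\iota).
\end{equation}

\textit{The barrier.} With $G$ as in Lemma \ref{l:wave}, define
\[
F_R(x)=S_R(x_+\wedge L)+\alpha_RB(x)+G(L-x_+),\qquad u_R^\pm(x)=e^{x-L}F_R(x).
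\]
The function $F_R^0=F_R-\alpha_RB$ is defined on all of $\R$ and is Lipschitz, uniformly in $R$. Moreover
\begin{equation}\label{eq:Fbound}
|F_R(x)|+|F^0_R(x)|\le C\big(1+(L-x_+)_+\big)\le CR .
\end{equation}
We need the behaviour of $F_R$ at both ends. Lemma \ref{l:wave}(ii) gives $G(L-x_+)=O((1+x_+)/R)$ and $G(L-x_+)=G(L)+O((1+x_+)^2/R^2)$. Expanding $\varphi_0$ and $\varphi_1$ at $0$, we obtain for all $x\in\X$,
\begin{equation}\label{eq:left}
F_R(x)=\begin{cases}H^\pm(x)+O\big((1+x_+)^3/R\big)&\text{in case (A)},\\[1mm]
\dfrac{2R}\pi+G(L)-\dfrac\pi{4R}J^\pm(x)+O\big((1+x_+)^4/R^2\big)&\text{in case (B)}.\end{cases}
\end{equation}
Expanding them at $1$, and using the definition of $b^\pm$, we obtain for all $x\in\R$,
\begin{equation}\label{eq:right}
F_R^0(x)=W^\pm(L-x)+O\big((1+(L-x)_+)^3/R\big).
\end{equation}
(For $x>L$ in \eqref{eq:left}, and for $x<0$ in \eqref{eq:right}, the error term dominates the other terms.)

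\begin{proposition}\label{p:barrier}
There is $c>0$ such that for all large $R$ and all $x\in\X$,
\[
u_R^+(x)\ge c\,e^{x-L}\qquad\text{and}\qquad\pm\big(u^\pm_{R'}-\T_*u^\pm_R\big)(x)\ge cR^{-2}e^{x-L}.
\]
\end{proposition}

\begin{proof}
Write $y=L-x$, and let $A>|b^\pm|$ be a large constant.

We begin with the first claim. On $[A,L-A]$ we have $R\varphi_0(x/R)\ge c(x\wedge(R-x))$, while the other terms of $F_R$ are bounded. So $F_R\ge1$ there if $A$ is large. For such an $A$ and the upper sign, \eqref{eq:left} and \eqref{eq:right} show that $F_R\ge c$ on $\{x\le A\}$ and on $\{y\le A\}$ when $R$ is large, since $H^+$ and $W^+$ are bounded away from zero.

For the second claim, put
\[
\Delta(x)=e^{-(1-\iota)\kappa}e^{L-x}\big(u^\pm_{R'}-\T_*u^\pm_R\big)(x)=e^{-\kappa}F_{R'}(x)-QF_R(x)+\mathcal N(x).
\]
Here $\mathcal N(x)$ is $e^{-(1-\iota)\kappa}e^{L-x}$ times the expectation of $\Psi((u_R^\pm(X_i)))$ for the chain associated with $\T_*$. For the upper sign $\mathcal N\ge0$. For the lower sign, Lemma \ref{l:basic}(ii) and \eqref{eq:Fbound} apply. In both cases
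\begin{equation}\label{eq:Nbound}
\pm\mathcal N(x)\ge-Ce^{-\delta_0(L-x_+)},\qquad x\le L .
\end{equation}
We show that $\pm\Delta\ge cR^{-2}$ on three regions in turn.

\medskip
\textit{Step 1: the region $A\le x\le L-A$.} In this step the constants do not depend on $A$. We evaluate the contribution of each of the three terms of $F_R$ to $e^{-\kappa}F_{R'}-QF_R$.

With all profiles evaluated at $s=x/R\in[0,1]$, Taylor's formula gives
\begin{align*}
e^{-\kappa}S_{R'}(x)-S_R(x)&=-\frac aR\varphi_0+\frac a{R^2}\Big(\iota(\varphi_0-s\varphi_0')-\varphi_1\Big)+O(R^{-3}),\\
PS_R(x)-S_R(x)&=\frac{\sigma^2}{2R}\varphi_0''+\frac1{R^2}\Big(\frac{\sigma^2}2\varphi_1''+\frac{m_3}6\varphi_0'''\Big)+O(R^{-3}).
\end{align*}
The terms of order $1/R$ agree, so by \eqref{eq:ode},
\[
e^{-\kappa}S_{R'}(x)-PS_R(x)=\pm\eta R^{-2}+O(R^{-3}).
\]
Let $\widetilde S_R(x)=S_R(x_+\wedge L)$. The function $S_R$ is uniformly Lipschitz, and $|S_R'(x')|\le C\alpha_R(1+|x'|)$ for all $x'$. Since $Y$ has exponential moments,
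\[
P\widetilde S_R(x)-PS_R(x)=O\big(\alpha_Re^{-\delta_0x}+e^{-\delta_0y}\big).
\]
Moreover $Q\widetilde S_R(x)-P\widetilde S_R(x)=O(\alpha_Re^{-\delta_0x})$. This follows from Lemma \ref{l:basic}(i), applied to $\widetilde S_R$ in case (A), and to $R(\widetilde S_R-S_R(0))$ in case (B), where $Q1=1$. Hence the middle term contributes
\[
\pm\eta R^{-2}+O\big(R^{-3}+\alpha_Re^{-\delta_0x}+e^{-\delta_0y}\big).
\]

The boundary term contributes $\alpha_R(1-Q)B(x)+O(R^{-2}\alpha_R|B(x)|)$.

For the third term $f(x')=G(L-x'_+)$, Lemma \ref{l:wave}(ii) gives $|f|+|f'|\le C(1+x'_+)/R$. So $Qf(x)=Pf(x)+O(R^{-1}e^{-\delta_0x})$, and also $Pf(x)=\check PG(y)+O(R^{-1}e^{-\delta_0x})$. Further,
\[
e^{-\kappa}G(y+\iota\kappa)=G(y)+O\Big(\frac{R^{-2}}{1+y}\Big),\qquad(1-\check P)G(y)=(1-\check P)W^\pm(y)+O(e^{-\delta_0y}).
\]

Adding these estimates, and using \eqref{eq:B}, \eqref{eq:Nbound} and Lemma \ref{l:wave}(iii), we find for large $A$ that
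\[
\begin{split}
\pm\Delta(x)\ge{}&R^{-2}\Big(\eta-\frac CR-C\alpha_R|B(x)|-\frac C{1+y}\Big)\\
&+\alpha_R\big(ce^{-\delta x}-Ce^{-\delta_0x}\big)+\big(c(1+y)^{-3}-Ce^{-\delta_0y}\big).
\end{split}
\]
As $\delta<\delta_0$, we can fix $A$ so large that the right-hand side is at least $\eta R^{-2}/2$ for all large $R$.

\medskip
\textit{Step 2: the region $x\le A$.} Here $Q$ maps $(1+x_+)^4$ to a bounded function, by \eqref{eq:mom}. In case (A), \eqref{eq:left} gives
\[
\Delta-\mathcal N=(1-Q)H^\pm+O(1/R),\qquad\text{and}\qquad\pm(1-Q)H^\pm\ge\eta e^{-\delta A}.
\]
In case (B) we have $Q1=1$ and $2\kappa R/\pi=\pi\sigma^2/(4R)+O(R^{-4})$. So \eqref{eq:left} and \eqref{eq:J} give
\[
\Delta-\mathcal N=-\frac{\pi\sigma^2}{4R}+\frac\pi{4R}(Q-1)J^\pm+O(R^{-2})=\pm\frac{\pi\eta}{4R}e^{-\delta x_+}+O(R^{-2}).
\]
By \eqref{eq:Nbound}, in both cases $\pm\Delta\ge c/R$ for large $R$.

\medskip
\textit{Step 3: the region $y\le A$.} All estimates in this step are uniform over the region, as $R\to\infty$. By \eqref{eq:right}, $e^{-\kappa}F_{R'}(x)=W^\pm(y)+o(1)$, and this quantity is bounded. In $e^{L-x}\T_*u_R^\pm(x)$ we make four successive replacements, using \eqref{eq:lip} for the last three.
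\begin{itemize}
\item Replacing $\T_*$ by $\T$ costs $O(1/R)$, by \eqref{eq:pert} and \eqref{eq:Fbound}.
\item Replacing $F_R$ by $F_R^0$ costs at most $\alpha_RQ|B|(x)$. This is $o(1)$, since $Q1$ is bounded and $Q(x,(-\infty,x/2])\le Ce^{-\eps x/2}$ by \eqref{eq:mom}.
\item Replacing $X_i$ by $x+V_i$ costs $O(Re^{-\delta_0x})$, by Lemma \ref{l:basic}(i).
\item Replacing $F_R^0$ by $W^\pm(L-\cdot)$ costs $O(1/R)$, by \eqref{eq:right}.
\end{itemize}
By \eqref{eq:Ddef}, the result is $W^\pm(y)-\mathcal DW^\pm(y)$. Therefore $\Delta(x)=\mathcal DW^\pm(y)+o(1)$, and Lemma \ref{l:wave}(iv) gives $\pm\Delta\ge c$ for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:general}]
Take $\iota=1$, and let $n_1$ be such that Proposition \ref{p:barrier} holds for both signs and all $n\ge n_1$. We have $u^-_{R_{n_1+1}}\le\T u^-_{R_{n_1}}\le\T1=q_1$. By induction,
\begin{equation}\label{eq:lower}
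q_j\ge u^-_{R_{n_1+j}},\qquad j\ge1.
\end{equation}
Since $q_1\le Ce^x$, there is $t\ge1$ such that $q_1\le t\,u^+_{R_{n_1}}$. By \eqref{eq:subhom} and induction, $q_{1+j}\le t\,u^+_{R_{n_1+j}}$ for all $j$. In view of \eqref{eq:Fbound}, this implies $\sup_xe^{-x}q_n(x)\to0$. Hence $q_{n_0}\le u^+_{R_{n_1}}$ for some $n_0$. A second induction, now without the factor $t$, gives
\begin{equation}\label{eq:upper}
q_{n_0+j}\le u^+_{R_{n_1+j}},\qquad j\ge0 .
\end{equation}

For fixed $k$ we have $R_{n+k}-R_n\to0$. In case (A), it follows from \eqref{eq:lower}, \eqref{eq:upper} and \eqref{eq:left} that
\[
e^{x-b^-}H^-(x)\le\liminf_{n\to\infty}e^{R_n}q_n(x)\le\limsup_{n\to\infty}e^{R_n}q_n(x)\le e^{x-b^+}H^+(x).
\]
In case (B) the same holds with $e^{R_n}/R_n$ in place of $e^{R_n}$ and $2/\pi$ in place of $H^\pm(x)$. Letting $\eta\to0$ and using \eqref{eq:blimit} proves (i). If $x_n-R_n\to b-y$, then by \eqref{eq:right} all limit points of $q_n(x_n)$ lie between the two numbers $e^{-(y+b^\pm-b)}W^\pm(y+b^\pm-b)$. Both tend to $w(y)$ as $\eta\to0$, which proves (ii).

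Now take $\iota=0$ and $\kappa$ small. The probability of eternal survival is $q=\lim_n\T_\kappa^n1$, and it satisfies $q=\T_\kappa q\le Ce^x$. From $u_R^-\le\T_\kappa u_R^-$ we get $u_R^-\le\T^n_\kappa1$ for all $n\ge1$, so $u_R^-\le q$. Proposition \ref{p:barrier} and \eqref{eq:Fbound} give $\T_\kappa u_R^+\le(1-cR^{-3})u_R^+$, and show that $t=\sup_xq(x)/u_R^+(x)$ is finite. If $t\ge1$, then \eqref{eq:subhom} yields $q=\T_\kappa q\le t(1-cR^{-3})u_R^+$, which contradicts the definition of $t$. Thus $u_R^-\le q\le u_R^+$. Part (iii) follows from \eqref{eq:left} and \eqref{eq:blimit}, on letting $\kappa\to0$ and then $\eta\to0$.
\end{proof}

\subsection{Branching random walks with absorption}

It remains to check the assumptions in our two models. The following standard consequence of renewal theory provides the limit $\ell$ in case (A).

\begin{lemma}\label{l:renewal}
Let $f$ be bounded and measurable on $\R$, and continuous on $(-\infty,0)$. Suppose that $g=(P-1)f$ is continuous and $O(e^{-\delta x})$ on $[0,\infty)$. Then $f$ has a limit at $+\infty$.
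\end{lemma}

\begin{proof}
Let $(\mathcal Y_k)$ be the random walk with steps distributed as $Y$, started from $x\ge0$, and let $\varsigma$ be the first time it is negative. Let $\mathcal U^-$ and $\mathcal U^+$ be the renewal measures of the absolute values of its strict descending and weak ascending ladder heights. Splitting the path at the first time it attains its minimum, and using duality, we have for $g_0\ge0$,
\[
\E\Big[\sum_{k<\varsigma}g_0(\mathcal Y_k)\Big]=\int_{[0,x]}\mathcal U^-(\dd s)\,\overline{g_0}(x-s),\qquad\overline{g_0}(s)=\int_{[0,\infty)}g_0(s+s')\,\mathcal U^+(\dd s').
\]
This is finite for $g_0=|g|$. Optional stopping therefore gives
\[
f(x)=\E[f(\mathcal Y_\varsigma)]-\int_{[0,x]}\overline g(x-s)\,\mathcal U^-(\dd s).
\]
The function $\overline g$ is continuous and decays exponentially, so it is directly Riemann integrable. The descending ladder heights are non-arithmetic with finite mean. By the key renewal theorem \cite[Chapter XI]{Fe}, the integral converges as $x\to\infty$ and $\mathcal Y_\varsigma$ converges in law to a distribution without atoms. The lemma follows.
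\end{proof}

We shall also use the following observation. Suppose that a kernel $Q'$ and a bounded function $\chi\ge0$ satisfy $(1-Q')\chi\ge e^{-\delta x_+}$. Then $\sum_{n\ge0}Q'^{\,n}e^{-\delta x_+}\le\chi$. Consequently, if $(Q'-1)f_0=O(e^{-\delta x_+})$, then
\begin{equation}\label{eq:harm}
\lim_{n\to\infty}Q'^{\,n}f_0=f_0+\sum_{n\ge0}Q'^{\,n}(Q'-1)f_0
\end{equation}
exists, is $Q'$-harmonic, and differs from $f_0$ by a bounded function.

\begin{proof}[Proof of Theorem \ref{t:brw}]
Take $\X=[0,\infty)$, with $X_i=x+V_i$ if this is non-negative and $X_i=-\infty$ otherwise. Then $q_n(x)=\PP(\mathcal L_n\le x)$, and \eqref{eq:mom} is clear. The left-hand side of \eqref{eq:close} is at most $\E[\sum_ie^{(1-\eps)(x+V_i)}]$, so \eqref{eq:close} holds.

Here $Qf(x)=\E[f(x+Y);\,x+Y\ge0]$. For $C_1>1$,
\[
(1-Q)\big(C_1-e^{-\delta\,\cdot}\big)(x)\ge e^{-\delta x}\Big(\E\big[e^{-\delta Y}\big]-1-\E\big[e^{-\delta Y};\,e^{-\delta Y}>C_1\big]\Big).
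\]
The bracket is positive for large $C_1$, which provides $\chi$. Apply \eqref{eq:harm} with $f_0(x)=x$, for which $(Q-1)f_0(x)=\E[(-x-Y)_+]$. The resulting harmonic function is the function $H>0$ of the statement, and $H-x$ is bounded. Extend $H$ by $0$ to $(-\infty,0)$. Then $(P-1)(H-x_+)=-\E[(-x-Y)_+]$ on $[0,\infty)$, so $H-x$ has a limit by Lemma \ref{l:renewal}. We are thus in case (A). Since $w(y)=\PP(\log(D/\mathbf e)\ge y)$, the result follows from parts (i) and (ii) of Theorem \ref{t:general}.
\end{proof}

\subsection{The weakly and intermediate subcritical regimes}

Let $d=d_c$. Choose $\tau>0$ such that $\xi^*_\tau$ is non-arithmetic. Any $\tau$ will do, unless $\xi^*$ is the sum of a drift and a compound Poisson process whose jumps generate a lattice $s\mathbb Z$. In that case the drift $g$ is non-zero by Assumption \ref{a:env}, and we take $g\tau/s$ irrational.

Let $Z_1,\dots,Z_K$ be the loads of the cells alive at time $\tau$, and put
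\[
x=\gamma\log z,\qquad X_i=\gamma\log Z_i,\qquad V_i=\gamma\xi^i_\tau,\qquad\mathfrak m_i=e^{\xi^i_\tau}.
\]
This defines a chain on $\X=\R$ for which $q_n(x)=\PP_z(T_0>n\tau)$. Let $\mathcal E$ be the $\sigma$-field generated by the genealogy, the fractions and the environments up to time $\tau$. By \eqref{eq:laplace},
\[
\E_z\big[e^{-\lambda Z_i}\,\big|\,\mathcal E\big]=e^{-zg_i(\lambda)},\qquad g_i(\lambda)=v_\tau(0,\lambda\mathfrak m_i,\xi^i),\qquad\E_z[Z_i\,|\,\mathcal E]=z\mathfrak m_i .
\]

\begin{lemma}\label{l:cell}
Assumptions \ref{a:brw} and \ref{a:close} hold for small $\eps$, with $\sigma^2=\tau\gamma^2\Lambda''(\gamma)$, and $g_i(\infty)<\infty$ a.s. The bounds \eqref{eq:mom} hold uniformly in $d\ge0$.
\end{lemma}

\begin{proof}
We have $\E[\sum_ie^{\theta V_i}]=\exp\{\tau(\Lambda(\gamma\theta)-d_c)\}$. This gives $\E[\sum_ie^{V_i}]=1$, $\E[Y]=0$ and the value of $\sigma^2$. The law of $Y$ is equivalent to that of $\gamma\xi^*_\tau$, so it is non-arithmetic. Put
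\[
\Upsilon_i=\sup_{s\le\tau}\big(e^{\xi^i_s}\vee e^{\xi^i_\tau-\xi^i_s}\big)\ge\mathfrak m_i .
\]
By \eqref{eq:mto}, time reversal and Doob's inequality, $\E[\sum_i\Upsilon_i^\vartheta]<\infty$. The number $K$ is dominated by the size of a Yule process, so it has all moments. By H\"older's inequality,
\begin{equation}\label{eq:Ups}
\E\Big[K\sum_i\Upsilon_i^\theta\Big]<\infty\qquad\text{for }0\le\theta<\vartheta .
\end{equation}
The left-hand side is largest for $d=0$. In particular Assumption \ref{a:brw} holds.

We next bound $g_i$. Write $v(s)=v_\tau(s,\lambda\mathfrak m_i,\xi^i)$. Since $\psi_0(\lambda)/\lambda$ is increasing, \eqref{eq:backward} gives
\[
\Upsilon_i\,\psi_0(v/\Upsilon_i)\le v'\le v\,\frac{\psi_0(\lambda\Upsilon_i)}{\lambda\Upsilon_i}.
\]
The first inequality yields $\int_{g_i(\lambda)/\Upsilon_i}^\infty\dd u/\psi_0(u)\ge\tau$. In the second we use the bound $\psi_0(u)\le Cu^{1+\beta}$ for $u\le1$. By Assumption \ref{a:branching}, we obtain
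\begin{equation}\label{eq:g}
g_i(\infty)\le C\Upsilon_i,\qquad0\le\mathfrak m_i\lambda-g_i(\lambda)\le C\mathfrak m_i\lambda\big(1\wedge(\lambda\Upsilon_i)^\beta\big).
\end{equation}
Hence $q_1(x)\le\E[\sum_i(1-e^{-zg_i(\infty)})]\le z^\gamma\E[\sum_ig_i(\infty)^\gamma]\le Ce^x$.

For $0<\theta\le1$, Jensen's inequality gives $\E_z[Z_i^\theta\,|\,\mathcal E]\le(z\Upsilon_i)^\theta$. For $1<\theta<1+\beta$, use the identity $u^\theta=c_\theta\int_0^\infty(e^{-\lambda u}-1+\lambda u)\lambda^{-1-\theta}\dd\lambda$ and the bound
\[
e^{-zg_i(\lambda)}-1+z\mathfrak m_i\lambda\le(z\mathfrak m_i\lambda)\wedge(z\mathfrak m_i\lambda)^2+z\big(\mathfrak m_i\lambda-g_i(\lambda)\big).
\]
With \eqref{eq:g}, they give $\E_z[Z_i^\theta\,|\,\mathcal E]\le C(z^\theta+z)\Upsilon_i^\theta$. Together with \eqref{eq:Ups}, this proves \eqref{eq:mom} as soon as $\gamma(1+\eps)<\vartheta\wedge(1+\beta)$.

Finally, let $\lambda=z^{-1/(1+\beta)}/\Upsilon_i$ and $\Delta_i=Z_i-z\mathfrak m_i$. By \eqref{eq:g},
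\[
\E_z\big[e^{-\lambda\Delta_i}-1+\lambda\Delta_i\,\big|\,\mathcal E\big]=e^{z(\mathfrak m_i\lambda-g_i(\lambda))}-1\le C .
\]
Since $|t|\le1+3(e^{-t}-1+t)$ for all real $t$, we get $\E_z[|\Delta_i|\,|\,\mathcal E]\le Cz^{1/(1+\beta)}\Upsilon_i$. Now $|Z_i^\gamma-(z\mathfrak m_i)^\gamma|\le|\Delta_i|^\gamma$. By Jensen's inequality and \eqref{eq:Ups}, the left-hand side of \eqref{eq:close} is at most $Ce^{x/(1+\beta)}$. This is enough if $\eps\le\beta/(1+\beta)$.
\end{proof}

We turn to the boundary. By Lemma \ref{l:basic}(i), for $x\ge0$,
\[
(Q-1)e^{-\delta x_+}=\big(\E[e^{-\delta Y}]-1\big)e^{-\delta x}+O(e^{-\delta_0x}).
\]
So there is $A_0\ge0$ such that this quantity is at least $ce^{-\delta x}$ for $x\ge A_0$. Suppose that $Q'$ is a sub-Markov kernel such that
\begin{equation}\label{eq:killed}
Q'(x,\cdot)=Q(x,\cdot)\quad\text{for }x>A_0,\qquad\sup_{x\le A_0}Q'1(x)<1 .
\end{equation}
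Then for large $C_1$, a multiple $\chi$ of $C_1-e^{-\delta x_+}$ satisfies $(1-Q')\chi\ge e^{-\delta x_+}$.

\begin{lemma}\label{l:A}
If $\gamma<1$, then case (A) of Assumption \ref{a:bdry} holds. The function $U(z)=z^\gamma H(\gamma\log z)$ is concave.
\end{lemma}

\begin{proof}
By H\"older's inequality, $\E_z[Z_i^\gamma\,|\,\mathcal E]\le(z\mathfrak m_i)^\gamma\,\PP_z(Z_i>0\,|\,\mathcal E)^{1-\gamma}$. Hence
\[
Q1(x)\le\E\Big[\sum_i\mathfrak m_i^\gamma\big(1-e^{-zg_i(\infty)}\big)^{1-\gamma}\Big].
\]
The right-hand side increases with $z$ and is less than $1$. So $Q'=Q$ satisfies \eqref{eq:killed}, which provides $\chi$.

Let $U_0(z)=\gamma z^\gamma\log z$ for $z\ge z_0$, and let $U_0$ be linear on $[0,z_0]$ with $U_0(0)=0$. For large $z_0$ this function is increasing and concave. The function $f_0(x)=e^{-x}U_0(e^{x/\gamma})$ is Lipschitz, is bounded on $(-\infty,0]$, and equals $x$ for large $x$. By Lemma \ref{l:basic}(i) and \eqref{eq:mom}, $(Q-1)f_0=O(e^{-\delta_0x_+})$. So by \eqref{eq:harm}, $H=\lim_nQ^nf_0$ is harmonic and $H-x_+$ is bounded.

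Given $\mathcal E$, the variable $Z_i$ is distributed as the value at time $z$ of a subordinator. If $f\ge0$ is increasing and concave, the function $z\mapsto\E_z[f(Z_i)\,|\,\mathcal E]$ therefore has non-negative and non-increasing increments, so it is increasing and concave too. It follows that $U$, a limit of such functions, is increasing and concave. As $U\ge0$ and $U(z)\to\infty$, it is positive on $(0,\infty)$.

Concavity gives $0\le zU'(z)\le U(z)$, and hence $|H|+|H'|\le C(1+x_+)$. By Lemma \ref{l:basic}(i), $(P-1)H=(P-Q)H=O(e^{-\delta_0x})$ on $[0,\infty)$. Lemma \ref{l:renewal} now applies to the continuous function $H-x_+$.
\end{proof}

\begin{lemma}\label{l:B}
If $\gamma=1$, then case (B) of Assumption \ref{a:bdry} holds.
\end{lemma}

\begin{proof}
We have $Q1=\E[\sum_i\mathfrak m_i]=1$. Given $\mathcal E$, the law of $Z_i$ is infinitely divisible with a bounded Laplace exponent. So it is compound Poisson, with L\'evy measure $zl_i$, where $l_i$ has total mass $g_i(\infty)$ and $\int u\,l_i(\dd u)=\mathfrak m_i$. Keeping only the event of exactly one jump, we get for $f\ge0$ and $x\le A_0$,
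\[
Qf(x)\ge\E\Big[\sum_i\exp\big\{-e^{A_0}g_i(\infty)\big\}\int uf(\log u)\,l_i(\dd u)\Big]=:\nu(f).
\]
The measure $\nu$ is non-zero. Thus $Q'(x,\cdot)=Q(x,\cdot)-\mathbf 1_{\{x\le A_0\}}\nu$ is a sub-Markov kernel satisfying \eqref{eq:killed}. By \eqref{eq:harm} with $f_0=x_+$, there is a $Q'$-harmonic function $H_0\ge0$ such that $H_0-x_+$ is bounded. It satisfies
\[
(Q-1)H_0=\nu(H_0)\mathbf 1_{\{x\le A_0\}}.
\]

We claim that $\nu(H_0)>0$. Otherwise $H_0$ is $Q$-harmonic. Choose $c>0$ with $\PP(Y>c)>0$. Since $\PP_z(Z_i\ge z\mathfrak m_i\,|\,\mathcal E)>0$, we have $Q(x,[x+c,\infty))>0$ for every $x$. As $H_0$ is positive near $+\infty$, it follows that $H_0=Q^nH_0$ is positive everywhere. This contradicts $\nu(H_0)=0$.

Given $g=O(e^{-\delta x_+})$, the function $\Gamma_0=\sum_nQ'^{\,n}g$ is bounded and $(1-Q)\Gamma_0=g-\nu(\Gamma_0)\mathbf 1_{\{x\le A_0\}}$. Hence $\Gamma=\Gamma_0-\nu(\Gamma_0)H_0/\nu(H_0)$ has the required properties.
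\end{proof}

\begin{proof}[Proof of Theorems \ref{t:weak}, \ref{t:inter} and \ref{t:more}]
By Lemmas \ref{l:cell}, \ref{l:A} and \ref{l:B}, Theorem \ref{t:general} applies, and $R_n=R(n\tau)$ in both regimes. For $n\tau\le t<(n+1)\tau$ we have $q_{n+1}(x)\le\PP_z(T_0>t)\le q_n(x)$, and $R_{n+1}-R_n\to0$. Part (i) of Theorem \ref{t:general} thus gives Theorems \ref{t:weak} and \ref{t:inter}.

Fix $y\in\R$ and, for large $z$, define $t$ by $R(t)=\gamma\log z-b+y$. Part (ii) gives
\[
\lim_{z\to\infty}\PP_z\big(R(T_0)-\gamma\log z>y-b\big)=w(y)=\PP\big(\log(D/\mathbf e)>y\big),
\]
which is Theorem \ref{t:more}(i).

For $d<d_c$, put $\kappa=\tau(d_c-d)$. The population with death rate $d_c$ is obtained from the one with death rate $d$ by killing cells independently at the additional rate $d_c-d$. Each cell alive at time $\tau$ is retained with conditional probability $e^{-\kappa}$, so $M_\kappa=e^\kappa M$. For $0\le u\le1$, the difference $\T_\kappa u-\T u$ is non-negative, and by \eqref{eq:lip} it is at most the expected sum of $u$ over the removed cells, which is $(e^\kappa-1)Mu$. By Lemma \ref{l:cell} we have a perturbation. Since $\sqrt{a/\kappa}=R_d$, part (iii) gives Theorem \ref{t:more}(ii).
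\end{proof}

\subsection{The $Q$-process}

\begin{proof}[Proof of Theorem \ref{t:Q}]
Write $q(t,z)=\PP_z(T_0>t)$, and let $Z^i_s$ be the loads of the finitely many cells alive at time $s$. By the Markov property, $\PP_z(A\,|\,T_0>s+t)=\E_z[I_t\mathbf 1_A]$ for $A\in\mathcal F_s$, where
\[
I_t=\frac{1-\prod_i\big(1-q(t,Z^i_s)\big)}{q(t+s,z)}.
\]
Since $R(t+s)-R(t)\to0$, Theorems \ref{t:weak} and \ref{t:inter} show that $I_t\to\mathcal M_s/U(z)$ a.s. As $\E_z[I_t]=1$, Fatou's lemma gives $\E_z[\mathcal M_s]\le U(z)$ for all $z$ and $s$. So $\mathcal M$ is a supermartingale. On the other hand, $\E_z[\mathcal M_{n\tau}]=U(z)$ for all $n$, because $QH=H$ when $\gamma<1$ and $Q1=1$ when $\gamma=1$. Hence $\mathcal M$ is a martingale. By Scheff\'e's lemma, $I_t\to\mathcal M_s/U(z)$ in $L^1$, and the theorem follows.
\end{proof}

\end{document}
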